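\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nor}{\operatorname{N}}
\newcommand{\Cen}{\operatorname{C}}
\newcommand{\sym}{\mathfrak S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

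\title[The subnormalizer conjecture]{The subnormalizer conjecture for groups with elementary abelian Sylow subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moret\'o and Rizo conjecture that the character values of a finite group at a
$p$-element are governed by the subnormalizer of that element. We prove the strong
form of their conjecture, and a blockwise version, for all primes $p$ and all finite
groups with elementary abelian Sylow $p$-subgroups. The proof counts covers of curves
of arbitrary genus and does not use the classification of finite simple groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite group, $p$ a prime and $P$ a Sylow $p$-subgroup of $G$. The McKay
conjecture, now a theorem of Cabanes and Sp\"ath \cite{CS}, says that $G$ and
$\Nor_G(P)$ have equally many irreducible characters of degree prime to $p$. Its
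refinements ask what else the two sets of characters share. Isaacs and Navarro
\cite{IN} predicted that degrees agree modulo $p$ up to sign, and Navarro \cite{N04}
that certain Galois automorphisms act in the same way on character values. Brunat and
Nath \cite{BN} established Navarro's conjecture for the alternating groups by computing
the irrationalities on both sides. Ruhstorfer and Schaeffer Fry proved it for $p=2$
\cite{RS1}, and for a smaller Galois group at all primes \cite{RS2}.

Behind these statements lies what Alperin \cite{Alp} called the main problem of block
theory: to recover the character values themselves from $p$-local data. Moret\'o and
Rizo have proposed an answer; see \cite{Mor}. For $X\subseteq G$, let $\Irr^X(G)$ be the
set of irreducible characters that do not vanish identically on $X$. For a $p$-element
$x$, let $\Sub_G(x)$ be generated by the $g\in G$ such that $\langle x\rangle$ is
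subnormal in $\langle x,g\rangle$. The \emph{strong subnormalizer conjecture} for $x$
asks for a bijection $\chi\mapsto\chi^*$ from $\Irr^{x}(G)$ to $\Irr^{x}(\Sub_G(x))$
with
$$\chi(1)_p=\chi^*(1)_p\quad\text{and}\quad\chi(x)=\pm\chi^*(x).$$
If $x$ is \emph{picky}, that is, if $P$ is the only Sylow $p$-subgroup containing it,
then $\Sub_G(x)=\Nor_G(P)$. The \emph{strong global picky conjecture} asks for one
bijection that serves all picky elements of $P$.

These strong forms can fail when $P$ is not abelian, for instance for the Suzuki groups
at $p=2$ \cite[\S3]{Mor}. The evidence for them has come from particular families. For
picky elements it includes $p$-solvable groups with $p$ odd (Moret\'o, Navarro and
Rizo), symmetric groups (Mart\'inez Madrid), many groups of Lie type (Malle and
Schaeffer Fry) and most sporadic groups (Breuer); see \cite[\S2]{Mor}. Souza \cite{Sou}
treated all $p$-elements of $p$-solvable groups of $p$-length one, for $p$ odd.

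We prove the following general result. Here $x_p$ is the $p$-part of $x$, and
$\bl(\chi)$ is the $p$-block of $\chi$.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group with an abelian Sylow $p$-subgroup $P$ of exponent $q>1$, and
let $\Nor_G(P)\le H\le G$. Set
$$X=\{x\in H\mid x_p\text{ has order }q\text{ and }\Cen_G(x_p^{q/p})\le H\}.$$
Then there are a bijection $\Irr^X(G)\to\Irr^X(H)$, $\chi\mapsto\chi^*$, and signs
$\varepsilon_\chi$ such that
\begin{enumerate}
\item $\chi(x)=\varepsilon_\chi\chi^*(x)$ for all $x\in X$;
\item $\chi(1)_p=\chi^*(1)_p$ and
$\chi(1)_{p'}\equiv\varepsilon_\chi\chi^*(1)_{p'}\pmod p$;
\item $\bl(\chi^*)^G=\bl(\chi)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $p$ be any prime and $G$ a finite group with elementary abelian Sylow
$p$-subgroups. Then the strong subnormalizer conjecture holds for every $p$-element of
$G$, and the strong global picky conjecture holds for $G$.
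\end{corollary}

The set $X$ is a union of $p$-sections, so the theorem also matches the values at
elements of mixed order. It does not settle Navarro's conjecture: we do not obtain
equivariance under his Galois automorphisms, and we do not treat non-abelian Sylow
subgroups. When $P$ is abelian but not elementary abelian, we reach only the elements
described in the theorem.

The closest earlier work is OpenAI's proof of the blockwise Alperin weight conjecture
\cite{OAI}, which in turn draws on W.~Chen's divisibility theorem \cite{Ch}. From
\cite{OAI} we take the plan of counting covers with many $p$-singular branch points and
of bounding their Galois orbits, using the independence of generic branch points and the
connectedness of special fibres. None of its results is used here. That argument rests
on genus-one curves of large index, and genus one only counts characters. To see values
we allow any genus $g$, and let the number $N$ of branch points tend $p$-adically to
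$2-2g$. The index is replaced by the observation that a symmetric multisection avoiding
the branch points has degree divisible by $N+2g-2$. For related statements on the
sphere, see \cite{ChS}. Our local analysis is a variant of the decomposition of
$p$-adic differential modules by spectral radius \cite{Ked}, and its eigenvalues are
akin to the deformation data of Raynaud and Wewers \cite{Ray,Wew}.

Section~\ref{sec:red} states the divisibility theorem for tuples on which everything
depends. Section~\ref{sec:local} attaches a normal $p$-subgroup to a derivation at a
point of a cover, and Section~\ref{sec:global} uses it to prove the divisibility
theorem. In Section~\ref{sec:verif} we deduce the statements on values and degrees.
Blocks are treated in Section~\ref{sec:block}.

\section{Reduction of the problem}\label{sec:red}

We keep the notation of Theorem~\ref{thm:main}, and assume as we may that
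$X\neq\emptyset$. Write $X^G$ for the union of the conjugates of $X$, and $\Omega=G/H$.
An element of $G$ is \emph{special} if it equals $x_p^{q/p}$ for some $x\in X^G$.

\begin{lemma}\label{lem:fix}
A special element fixes exactly one point of $\Omega$. So does any element of $X^G$, and
any $p$-subgroup containing a special element. In particular $X^G\cap H=X$, elements of
$X$ that are conjugate in $G$ are conjugate in $H$, and $|G:H|\equiv1\pmod p$.
\end{lemma}

\begin{proof}
Up to conjugacy, a special element $v$ lies in $P$ and satisfies $\Cen_G(v)\le H$.
Suppose that $g^{-1}vg\in H$. After multiplying $g$ on the right by an element of $H$,
we have $g^{-1}vg\in P$. As $P$ is abelian, Burnside's fusion lemma gives
$g\in\Cen_G(v)\Nor_G(P)\subseteq H$. This proves the first assertion. The others follow,
because elements of $X^G$ and $p$-subgroups of $G$ have at least one fixed point.
\end{proof}

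For $g,N\ge1$, a \emph{$(g,N)$-tuple} is a family
$(a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_N)$ of elements of $G$ such that
$$[a_1,b_1]\cdots[a_g,b_g]\,x_1\cdots x_N=1\quad\text{and}\quad x_1,\dots,x_N\in X^G.$$
Its \emph{type} is the multiset of the conjugacy classes of the $x_j$. It is
\emph{local} if the group it generates fixes a point of $\Omega$.

\begin{theorem}\label{thm:div}
Let $g,h\ge1$ and $N\ge h+2$, and assume that $(N+2g-2)_p\ge p^h(h+1)|G|$. Then the
number of non-local $(g,N)$-tuples of any given type is divisible by $p^h$.
\end{theorem}

We will also need one fact from block theory, for which we refer to \cite{N98} and
\cite{AB}. For a block $B$, write $\lambda_B$ for its central character over
$k_0=\overline{\mathbb F}_p$.

\begin{lemma}\label{lem:unit}
Let $\Gamma$ be a finite group with abelian Sylow $p$-subgroups. Suppose that
$\chi\in\Irr(B)$ does not vanish identically on the $p$-section of a $p$-element $u$.
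Then $\lambda_B$ is non-zero on some class sum contained in this section.
\end{lemma}

\begin{proof}
By Brauer's second main theorem there is a block idempotent $e$ of
$k_0\Cen_\Gamma(u)$ such that $(u,e)$ is a $B$-subsection. Choose a maximal $B$-subpair
$(D,e_D)$ containing $(\langle u\rangle,e)$. Let $z=\sum u'e'$, where $(u',e')$ runs
over the $\Gamma$-conjugates of $(u,e)$. Block idempotents are supported on $p$-regular
elements, so $z$ is a central element supported on the section of $u$. We have
$$\lambda_B(z)=\lambda_{e_D}(\Br_D(z)),\qquad
\Br_D(z)=\sum_{u'\in\Cen_\Gamma(D)}u'\Br_D(e').$$
The block $e_D$ of $\Cen_\Gamma(D)$ has the central defect group $D$, so its characters
vanish on elements whose $p$-part is not in $D$. Hence $\lambda_{e_D}$ kills the sum of
the terms with $u'\notin D$. A term with $u'\in D$ contributes $1$ if
$(\langle u'\rangle,e')\le(D,e_D)$, and $0$ otherwise. As $D$ is abelian, the pairs that
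contribute $1$ form one orbit under the $p'$-group $\Nor_\Gamma(D,e_D)/\Cen_\Gamma(D)$.
Thus $\lambda_B(z)\neq0$.
\end{proof}

\section{Covers of curves. The local case}\label{sec:local}

In this section $J$ is a subgroup of $G$, so its $p$-subgroups are abelian of exponent
dividing $q$. All function fields have characteristic $0$ and contain the $|G|$-th roots
of unity. A derivation $\delta$ extends uniquely to any finite extension, and commutes
with the Galois group. We always write
$$\Theta=q\delta.$$

\subsection{Discrete valuations}

A derivation of a discretely valued field is \emph{logarithmic} if $|\delta b|\le|b|$
for all $b$. Equivalently, it preserves the valuation ring and its maximal ideal. This
property persists in tamely ramified extensions. Indeed, after completion such an
extension consists of an \'etale extension followed by the extraction of an $e$-th root
of a uniformizer, with $e$ a unit.

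Let $\cO$ be a discrete valuation ring with fraction field $K$, uniformizer $\pi$ and
residue field $\kappa$ of characteristic $p$. Let $\delta$ be a logarithmic derivation
of $K$, and $L/K$ a Galois extension with group $J$. Choose a valuation $w$ of $L$ above
$\cO$, and let $Q$ be the Sylow $p$-subgroup of its inertia group. Then $L^Q/K$ is tame
at $w$, so $\delta$ is logarithmic on $L^Q$.

For $\lambda\in\Irr(Q)$, choose $y_\lambda\in L^\times$ on which $Q$ acts through
$\lambda$. Then $y_\lambda^q\in L^Q$, so that
$$\Theta y_\lambda/y_\lambda=\delta(y_\lambda^q)/y_\lambda^q$$
is a $w$-integral element of $L^Q$. We denote its residue by $\varphi(\lambda)$. It does
not depend on the choice of $y_\lambda$, because $p$ divides $q$. The map $\varphi$ is a
homomorphism from $\Irr(Q)$ to the additive group of the residue field, and it is
equivariant under the decomposition group. Hence
$$\Phi(T)=\prod_{\lambda\in\Irr(Q)}(T-\varphi(\lambda))$$
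lies in $\kappa[T]$, and it is independent of $w$. Replacing $\delta$ by $b\delta$, with
$b\in\cO$, multiplies $\varphi$ by the residue of $b$.

\begin{lemma}\label{lem:lattice}
The field $L$ contains a $\Theta$-stable $\cO$-lattice. For any such lattice $\Lambda$,
the operator $\Theta$ is $\kappa$-linear on $\Lambda/\pi\Lambda$, with characteristic
polynomial $\Phi^{|J:Q|}$.
\end{lemma}

\begin{proof}
Linearity follows from $\Theta(bm)=b\Theta m+q\delta(b)m$. We may complete $K$, which
replaces $L$ by the product of the fields $L_w$. Let $\cO_w$ be the valuation ring of
$L_w^Q$. The lattice $\bigoplus_\lambda\cO_wy_\lambda$ of $L_w$ is $\Theta$-stable.
Modulo $\pi$, the operator $\Theta$ acts on the summand $\cO_wy_\lambda$ as
multiplication by a lift of $\varphi(\lambda)$. The sum of these lattices over all $w$
therefore has the stated characteristic polynomial.

To compare two stable lattices, we may assume that
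$\pi\Lambda\subseteq\Lambda'\subseteq\Lambda$. Multiplication by $\pi$ gives an
isomorphism $\Lambda/\Lambda'\to\pi\Lambda/\pi\Lambda'$ that commutes with $\Theta$.
Thus both reductions are extensions of $\Lambda/\Lambda'$ and $\Lambda'/\pi\Lambda$, in
one order or the other.
\end{proof}

\subsection{The subgroup attached to a derivation}

Let $(A,\fm)$ be a complete normal Noetherian local domain with residue characteristic
$p$. Let $B$ be its integral closure in a Galois extension $L$ of its fraction field,
with group $J$. A derivation $\delta$ of $A$ is \emph{admissible} if it preserves every
prime of height one that contains $p$ or is ramified in $B$. For a prime $\fq$ of $B$ of
height one containing $p$, the preceding construction then gives a group $Q_\fq$ and a
homomorphism $\varphi_\fq$. The integral closure of $B/\fq$ in an algebraic closure of
its fraction field is a local ring. The word ``unit'' in (a) below refers to this ring.

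\begin{proposition}\label{prop:local}
Let $\delta$ be admissible. There is a normal subgroup $Z$ of $J$ with the following
properties.
\begin{enumerate}
\item[(a)] For every $\fq$ as above, the $\varphi_\fq(\lambda)$ are integral over
$B/\fq$. We have $Z\le Q_\fq$, and $\lambda$ is trivial on $Z$ if and only if
$\varphi_\fq(\lambda)$ is not a unit.
\item[(b)] Suppose that $tA$ is a non-zero prime not containing $p$, that
$\delta A\subseteq tA$, and that $\delta t=ct$ with $c\in A^\times$. If the inertia group
of a prime $\fr$ above $tA$ has order divisible by $q$, then $Z$ contains its subgroup of
order $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a prime of height one not containing $p$, either $B$ is unramified, or it is tamely
ramified and $\delta$ is logarithmic. As $B$ is normal, $\delta$ preserves $B[1/p]$.
Lemma~\ref{lem:lattice}, applied at the primes above $p$, then gives an integer $r$ with
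$p^r\Theta^nB\subseteq B$ for all $n\ge 0$. Hence
$$M=\sum_{n\ge0}A\,\Theta^nB$$
is a finite $\Theta$-stable $A$-module. Limits below are $\fm$-adic. By the Artin--Rees
lemma, they may be taken in any finite $A$-submodule of $L$ containing the sequence. Set
$$L_0=\{b\in B[1/p]\mid\Theta^nb\to0\},\qquad M_0=M\cap L_0.$$
By the Leibniz rule, $L_0$ is a $J$-stable subring containing $A[1/p]$. Its fraction
field is therefore $L^Z$ for a normal subgroup $Z$ of $J$, and $M_0$ is an $A$-module of
rank $|J:Z|$.

Since $q\in\fm$, the operator $\Theta$ preserves the $\fm$-adic filtration of $M$ and is
$A/\fm$-linear on its graded pieces. Fitting's lemma holds on these pieces and passes to
extensions. So each additive group $M/\fm^jM$ is canonically the direct sum of a part on
which $\Theta$ is nilpotent and a part on which it is bijective. Passing to the limit, we
see that $\Theta$ is bijective on $M/M_0$.

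(a) Let $\fp=\fq\cap A$ and $Q=Q_\fq$. As $M/M_0$ has no $p$-torsion, the sequence
$0\to M_0\to M\to M/M_0\to0$ stays exact after tensoring with the residue field
$\kappa(\fp)$. Modulo $\fp$ the operator $\Theta$ is linear on all three modules, so its
eigenvalues over $\kappa(\fp)$ are integral over $A/\fp$. They are non-units on $M_0$,
because $\Theta$ is nilpotent on $M_0/\fm M_0$. They are units on $M/M_0$, because
$\Theta$ is surjective there.

Let $W$ be the group of those $\lambda$ for which $\varphi_\fq(\lambda)$ is not a unit.
Lemma~\ref{lem:lattice} for the lattice $M_\fp$ gives the integrality of
$\varphi_\fq$, and also
$$|J:Z|=|J:Q|\,|W|.$$
The same lemma for the lattice $(M_0)_\fp$ of $L^Z$ shows that $W$ contains all
characters of $Q$ that are trivial on $Q\cap Z$. Thus
$|Q:Q\cap Z|\le|W|=|Q|/|Z|$. This forces $Z\le Q$ and $W=\Irr(Q/Z)$.

(b) The inertia group of $\fr$ is cyclic, of order $e$ with $e_p=q$. It acts trivially on
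the residue field and faithfully on the cotangent line. Let $v$ be an element of order
$p$ in it, and suppose that $v\notin Z$. Then $v$ has an eigenvector $b\in M_0$ with
non-trivial eigenvalue, so the order $i$ of $b$ at $\fr$ is prime to $p$.

The derivation induced by $\delta$ on the residue field of $\fr$ is zero, and
$\delta t=ct$. Hence $\Theta$ acts on $\fr^iB_\fr/\fr^{i+1}B_\fr$ as multiplication by
$\gamma=qci/e$, which is a unit of $A$. The image of $M\cap\fr^iB_\fr$ in this quotient
is a finite $A$-module. In it the class $\bar b$ is non-zero, while
$\gamma^n\bar b\to0$. This contradicts Krull's intersection theorem.
\end{proof}

\begin{remark}\label{rk:completion}
We apply the proposition as follows. Let $\cY$ be an excellent normal integral scheme,
and $\cV$ its normalization in a Galois extension with group $J$. Let $z\in\cV$ be a
point of residue characteristic $p$, with image $y$. Let $\delta$ be a derivation of
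$\cO_{\cY,y}$ that is admissible, in the same sense as above.

By excellence, the completions at $y$ and $z$ are normal domains. They form a Galois
extension whose group is the stabilizer of $z$. Prime ideals generate radical ideals in
the completion, so $\delta$ remains admissible. We write $Z(z,\delta)$ for the resulting
subgroup. Every prime divisor $\alpha$ through $z$ lies below a prime of height one of
the completion, and the two have the same inertia group. If $\alpha$ lies above $p$, they
also have the same $\varphi$, since the same elements $y_\lambda$ can be used for both.
\end{remark}

\section{Covers of curves. The global case}\label{sec:global}

\subsection{Divisors avoiding the marked points}

Let $C$ be a smooth projective connected curve of genus $g$ over $k_0$. We number the
factors of $C\times C^N$ from $0$ to $N$, and write $\Delta_{ij}$ for the diagonals. The
group $\sym_N$ permutes the last $N$ factors.

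\begin{lemma}\label{lem:degree}
Let $N\ge3$, and let $\mathbf T$ be an effective $\sym_N$-invariant divisor on
$C\times C^N$. Assume that $\mathbf T\cap\Delta_{01}$ is contained in the union of the
$\Delta_{ij}$ with $1\le i<j\le N$. Then the degree of $\mathbf T$ over $C^N$ is
divisible by $N+2g-2$.
\end{lemma}

\begin{proof}
Identify $\Delta_{01}$ with $C^N$. By symmetry there are integers $a,b$ such that
$$\mathbf T|_{\Delta_{01}}=a\sum_{j\ge2}\Delta_{1j}+b\sum_{2\le i<j}\Delta_{ij}.$$
For a set $I$ of indices, let $d(I)$ be the degree of $\cO(\mathbf T)$ on a curve along
which the coordinates in $I$ are equal and vary, the others being fixed. Put
$d_i=d(\{i\})$ and $d_{ij}=d(\{i,j\})-d_i-d_j$. The theorem of the cube
\cite[\S10]{Mum} gives
$$d(\{0,1,2\})-d(\{0,1\})-d_2=d_{02}+d_{12}.$$
For the divisor $\Delta_{ij}$, the corresponding numbers are $d_i=d_j=1$ and
$d_{ij}=-2g$, and all the others vanish. Computing degrees on $\Delta_{01}$, we obtain
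\begin{align*}
d_2&=a+(N-2)b,& d_0+d_1+d_{01}&=(N-1)a,\\
d_{23}&=-2gb,& d_{02}+d_{12}&=-2ga.
\end{align*}
By symmetry $d_1=d_2$, $d_{01}=d_{02}$ and $d_{12}=d_{23}$. Therefore
$d_0=(a-b)(N+2g-2)$.
\end{proof}

\subsection{The cover attached to a tuple}

We now begin the proof of Theorem~\ref{thm:div}. Let $R$ be the ring obtained by
adjoining the $|G|$-th roots of unity to the Witt ring $W(k_0)$. Lift $C$ to a smooth
projective curve $\cC$ over $R$. Let $F_1$ be the function field of $\cC^N$, and
$F=F_1^{\sym_N}$. The special fibre defines a discrete valuation on $F_1$, which is
unramified over $F$. The residue fields of $F_1$ and $F$ are $k_1=k_0(C^N)$ and
$k=k_1^{\sym_N}$.

The projections are points $\xi_1,\dots,\xi_N\in\cC(F_1)$, and their complement $U$ is
defined over $F$. Choose a base point in $\cC(R)$. By \cite[XIII, 2.12]{SGA}, the
$(g,N)$-tuples correspond to the continuous homomorphisms
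$\rho:\pi_1(U_{\overline F})\to G$ whose local monodromies lie in $X^G$. The group
$\Gal(\overline F/F)$ acts on these homomorphisms, and preserves their images. It also
preserves their types, because it permutes the $\xi_j$ and fixes the $|G|$-th roots of
unity. So it is enough to prove that the orbit of each non-local $\rho$ has size
divisible by $p^h$.

Suppose that this fails for $\rho$. Let $J$ be the image of $\rho$, and $F'$ the fixed
field of its stabilizer. Using the base point, extend $\rho$ to $\pi_1(U_{F'})$ by the
trivial map on $\Gal(\overline F/F')$. This gives a geometrically connected $J$-Galois
cover $V\to\cC_{F'}$, branched only at the $\xi_j$.

The degree $[F':F]$ is not divisible by $p^h$, and it is the sum of the local degrees
above the valuation of $F$. Hence there is a valuation of $F'$ above it whose residue
field $k'$ satisfies
\begin{equation}\label{eq:small}
[k':k]_p\le p^{h-1}.
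\end{equation}
Extend this valuation to $F''=F'F_1$, and let $O$ be its valuation ring. The extension
$F''/F'$ is Galois and unramified there, so the residue field $k''=k'k_1$ is Galois over
$k'$.

Let $\cS$ be the normalization in $F''$ of the complement of the diagonals in $\cC^N$.
Then $O$ is the local ring of a point $\eta\in\cS$. Put $\cY=\cC\times_R\cS$, and let
$\cV$ be the normalization of $\cY$ in the function field of $V_{F''}$. The $\xi_j$ are
disjoint sections of $\cY\to\cS$. Every other branch divisor of $\cV\to\cY$ is pulled
back from $\cS$.

Let $\cA$ be the set of irreducible components of the fibre $\cV_\eta$, which $J$
permutes transitively. The closure of $\alpha\in\cA$ is a prime divisor of $\cV$. We
write $Q_\alpha$ for the Sylow $p$-subgroup of its inertia group.

\begin{lemma}\label{lem:section}
Let $z\in\cV$ be a point of residue characteristic $p$ above a section $\xi_j$. Then
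there is a special element that lies in $Q_\alpha$ for all $\alpha\in\cA$ whose closure
contains $z$.
\end{lemma}

\begin{proof}
Choose an \'etale coordinate $\tau$ on $\cC$ near the image of $z$. Then
$t=\tau-\tau(\xi_j)$ is a local equation of $\xi_j$. The $\cO_{\cS}$-linear derivation
$\delta=t\,\partial/\partial\tau$ preserves this section and all divisors pulled back
from $\cS$, so it is admissible. The ideal generated by $t$ remains prime after
completion, because $\cS$ is normal and excellent. The inertia groups above $\xi_j$ are
generated by elements of $X^G$. By Proposition~\ref{prop:local}, the group $Z(z,\delta)$
contains a special element and is contained in each of the $Q_\alpha$ in question.
\end{proof}

Each $\alpha\in\cA$ has a point above $\xi_1$, so $Q_\alpha$ contains a special element.
By Lemma~\ref{lem:fix}, it has a unique fixed point $\ell(\alpha)\in\Omega$. The map
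$\ell:\cA\to\Omega$ is $J$-equivariant. Let $T''$ be the finite set of closed points of
$C_{k''}$ above which two components $\alpha,\beta$ with $\ell(\alpha)\neq\ell(\beta)$
meet. We regard $T''$ as a reduced divisor.

\begin{lemma}\label{lem:T}
The divisor $T''$ is non-zero and is defined over $k'$. Its closure in $\cY$ is disjoint
from all the sections $\xi_j$.
\end{lemma}

\begin{proof}
The scheme $\cV_O$ is normal and proper over $O$, with geometrically connected generic
fibre. By Zariski's connectedness theorem, $\cV_\eta$ is connected. If $T''$ were empty,
$\ell$ would be constant, so $J$ would fix a point of $\Omega$. This is impossible, since
$\rho$ is not local.

The decomposition group of $O$ in $\Gal(F''/F')$ acts on $\cV_O$ and commutes with $J$.
It therefore preserves $\ell$. As it maps onto $\Gal(k''/k')$, the divisor $T''$ descends
to $k'$.

Finally, the map $\cV\to\cY$ is closed. So a point in the closure of $T''$ lies below a
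point common to the closures of two components $\alpha,\beta$ with
$\ell(\alpha)\neq\ell(\beta)$. By Lemma~\ref{lem:fix}, the groups $Q_\alpha$ and
$Q_\beta$ share no special element. Lemma~\ref{lem:section} now gives the last assertion.
\end{proof}

\subsection{Moving the branch points}

We bound $T''$ by means of a derivation that moves only a few of the $\xi_j$.

\begin{proposition}\label{prop:bound}
We have $\deg T''\le(h+1)|G|$.
\end{proposition}

\begin{proof}
Choose an \'etale coordinate $\tau$ on $\cC$ near the generic point of $C$. Put
$\tau_j=\tau(\xi_j)$ and $\partial_j=\partial/\partial\tau_j$. The $\partial_j$ are
logarithmic derivations of $F_1$, and they extend to $F''$.

By \eqref{eq:small}, the inseparable degree of $k''/k_1$ is at most $p^{h-1}$. Consider
the completion $\widehat F''$ as an extension of the completion of $F_1$. Its valuation
ring $\widehat O$ is generated, over that of the maximal unramified subextension, by a
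uniformizer $\pi$ and $h-1$ further elements $\theta_1,\dots,\theta_{h-1}$. For
$(c_j)\in O^{h+1}$, the derivation
$$\partial=c_1\partial_1+\dots+c_{h+1}\partial_{h+1}$$
is therefore logarithmic as soon as $\partial\pi/\pi$ and the $\partial\theta_i$ lie in
$\widehat O$. These conditions define the kernel of an $O$-linear map
$O^{h+1}\to(\widehat F''/\widehat O)^h$. The image of this map is generated by at most
$h$ elements, so the kernel contains a vector one of whose entries is a unit. Fix such a
vector, and set $c_j=0$ for $j>h+1$.

Let $\delta$ be the derivation of $\cC_O$ that is zero on $\cO_{\cC}$ and equals
$\partial$ on $O$. The local equation $t_j=\tau-\tau_j$ of $\xi_j$ satisfies
$\delta t_j=-c_j$. Write $\bar\xi_j\in C(k'')$ for the reduction of $\xi_j$. Then
$\delta$ is admissible at every closed point of $C_{k''}$ other than
$\bar\xi_1,\dots,\bar\xi_{h+1}$, and $t_j\delta$ is admissible at $\bar\xi_j$.

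For $\alpha\in\cA$, let $\varphi_\alpha$ be the homomorphism attached to $\delta$. Let
$Z_\alpha\le Q_\alpha$ be the intersection of the kernels of the characters in
$\ker\varphi_\alpha$. We claim that $Z_\alpha$ contains a special element. Take $j$ with
$c_j$ a unit, and a point $z\in\alpha$ above $\bar\xi_j$. By
Proposition~\ref{prop:local}(b), the group $Z(z,t_j\delta)$ contains a special element.
The homomorphism attached to $t_j\delta$ is $\bar t_j\varphi_\alpha$, so
Proposition~\ref{prop:local}(a) gives $Z(z,t_j\delta)\le Z_\alpha$. This proves the
claim.

Now set
$$a=\prod_{\varphi_\alpha(\lambda)\neq0}\varphi_\alpha(\lambda).$$
Up to sign, this is the last non-zero coefficient of $\Phi$. So it lies in
$k''(C)^\times$ and does not depend on $\alpha$. By Proposition~\ref{prop:local}(a), it
is regular outside $\bar\xi_1,\dots,\bar\xi_{h+1}$, and has poles of order at most $|G|$
at these points. Its divisor of zeros thus has degree at most $(h+1)|G|$.

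It remains to see that $a$ vanishes on $T''$. By Lemma~\ref{lem:T}, no $\bar\xi_j$ lies
in $T''$. Let $y$ be any other closed point with $a(y)\neq0$, and let $z\in\alpha$ lie
above $y$. All the non-zero $\varphi_\alpha(\lambda)$ are integral at $z$ and their
product is a unit, so each of them is a unit. Hence $Z(z,\delta)=Z_\alpha$. This group
contains a special element, and it lies in $Q_\beta$ for every component $\beta$ through
$z$. All these components therefore have the same image under $\ell$, and $y\notin T''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
By Lemma~\ref{lem:T}, the divisor $T''$ comes from $C_{k'}$. Push it forward to $C_k$,
pull the result back to $C_{k_1}$, and take its closure $\mathbf T$ in $C\times C^N$.
This is an $\sym_N$-invariant divisor, of degree $[k':k]\deg T''>0$ over $C^N$.

Over the complement of the diagonals of $C^N$, the support of $\mathbf T$ is the union of
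the $\sym_N$-translates of the image of the closure of $T''$ in $\cY$. By
Lemma~\ref{lem:T}, it does not meet $\Delta_{01}$ there. Lemma~\ref{lem:degree} now shows
that $N+2g-2$ divides $[k':k]\deg T''$. With \eqref{eq:small} and
Proposition~\ref{prop:bound}, we obtain
$$(N+2g-2)_p\le p^{h-1}(h+1)|G|,$$
contrary to the hypothesis.
\end{proof}

\section{Verification of the subnormalizer conjecture}\label{sec:verif}

We now prove parts (1) and (2) of Theorem~\ref{thm:main}. Let $E$ be a finite extension
of $\mathbb Q_p$ containing the $|G|$-th roots of unity, with valuation ring $\cO_E$ and
a sufficiently large residue field $\mathbb F_s$. We view all characters as $E$-valued.

Let $f:X\to\cO_E$ be $H$-invariant. By Lemma~\ref{lem:fix}, it extends uniquely to a
$G$-invariant function on $X^G$. For $\Gamma\in\{G,H\}$ and $\chi\in\Irr(\Gamma)$, set
\begin{equation}\label{eq:forms}
t_\chi(f)=\frac1{|H|}\sum_{x\in X}f(x)\chi(x),\qquad
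\omega_\chi(f)=\frac{|\Gamma|}{\chi(1)}\,t_\chi(f).
\end{equation}
Then $\omega_\chi(f)\in\cO_E$ is the value of the central character of $\chi$ on
$\sum f(x)x$. Here the sum is over $X^G$ if $\Gamma=G$, and over $X$ if $\Gamma=H$. Both
linear forms are zero if $\chi\notin\Irr^X(\Gamma)$. If $\chi\in\Irr^X(\Gamma)$, then the
reduction $\bar\omega_\chi$ is a non-zero linear form over $\mathbb F_s$, by
Lemma~\ref{lem:unit}.

Choose $f$ so that, for all $\chi,\psi\in\Irr^X(G)\sqcup\Irr^X(H)$,
\begin{enumerate}
\item[(i)] $\omega_\chi(f)$ is a unit;
\item[(ii)] $\bar\omega_\chi(f)=\bar\omega_\psi(f)$ only if
$\bar\omega_\chi=\bar\omega_\psi$;
\item[(iii)] $t_\chi(f)^2=t_\psi(f)^2$ only if $t_\chi=\pm t_\psi$.
\end{enumerate}
This is possible. We first choose the reduction of $f$ outside finitely many hyperplanes
over $\mathbb F_s$, and then a lift outside finitely many hyperplanes over $E$.

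Give a $(g,N)$-tuple the weight $f(x_1)\cdots f(x_N)$, which depends only on its type. By
the formula of Frobenius \cite[Theorem~A.1.10]{LZ}, the total weight of all
$(g,N)$-tuples is $|G|\,S_G(g,N)$, where
$$S_\Gamma(g,N)=\sum_{\chi\in\Irr(\Gamma)}
\Bigl(\frac{|\Gamma|}{\chi(1)}\Bigr)^{2g-2}\omega_\chi(f)^N
=\sum_{\chi\in\Irr^X(\Gamma)}t_\chi(f)^{2-2g}\,\omega_\chi(f)^{N+2g-2}.$$
A local tuple fixes exactly one point of $\Omega$. Those that fix the coset $H$ are the
tuples in $H$ with all $x_j\in X$. So the local tuples have total weight
$|G:H|\,|H|\,S_H(g,N)$, and the non-local ones have total weight
$$|G|\,\bigl(S_G(g,N)-S_H(g,N)\bigr).$$

Fix $g,j\ge1$, put $N=js^m+2-2g$, and let $m\to\infty$. By Theorem~\ref{thm:div}, the
last expression tends to $0$ in $E$. On the other hand, $\omega_\chi(f)^{s^m}$ tends to
the Teichm\"uller lift $\zeta_\chi$ of $\bar\omega_\chi(f)$. We obtain the exact identity
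\begin{equation}\label{eq:key}
\sum_{\chi\in\Irr^X(G)}t_\chi(f)^{2-2g}\zeta_\chi^{\,j}
=\sum_{\psi\in\Irr^X(H)}t_\psi(f)^{2-2g}\zeta_\psi^{\,j}
\qquad(g,j\ge1).
\end{equation}

The functions $(g,j)\mapsto a^{1-g}b^j$ attached to distinct pairs
$(a,b)\in(E^\times)^2$ are linearly independent. Hence the pairs
$(t_\chi(f)^2,\zeta_\chi)$ form the same multiset for $G$ and for $H$. By (ii) and (iii),
there are a bijection $\chi\mapsto\chi^*$ and signs $\varepsilon_\chi$ such that
$$t_\chi=\varepsilon_\chi t_{\chi^*}\quad\text{and}\quad
\bar\omega_\chi=\bar\omega_{\chi^*}$$
as linear forms. The first equality is part (1) of the theorem. By \eqref{eq:forms},
$$\frac{\omega_\chi(f)}{\omega_{\chi^*}(f)}
=\varepsilon_\chi\,|G:H|\,\frac{\chi^*(1)}{\chi(1)},$$
and the second equality says that this rational number is a $p$-adic unit congruent to
$1$ modulo $p$. Since $|G:H|\equiv1\pmod p$, part (2) follows.

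\begin{proof}[Proof of Corollary~\ref{cor:main}]
Here $q=p$, and there is nothing to prove for $x=1$. Let $1\neq x\in P$ and
$H=\Sub_G(x)$. Clearly $\Cen_G(x)\le H$. If $g\in\Nor_G(P)$, then
$$\langle x\rangle\trianglelefteq P\cap\langle x,g\rangle\trianglelefteq\langle x,g\rangle,$$
so $\Nor_G(P)\le H$. Thus $x\in X$. By (1), the bijection restricts to a bijection
$\Irr^x(G)\to\Irr^x(H)$, and it has the required properties by (1) and (2).

For the second assertion take $H=\Nor_G(P)$, assuming as we may that $P\neq1$. The
centralizer of a picky element of $P$ normalizes $P$. So all non-trivial picky elements
of $P$ lie in $X$, and one bijection serves them all. If the identity is picky, then
$H=G$ and the claim is trivial.
\end{proof}

\section{Blockwise subnormalizer conjecture}\label{sec:block}

It remains to prove part (3) of Theorem~\ref{thm:main}. Let $\chi\in\Irr^X(G)$. Choose
$x\in X$ with $\chi(x)\neq0$, and put $u=x_p$ and $L=\Cen_G(u)$. Then $L\le H$, and
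$uy\in X$ for every $p$-regular $y\in L$. By (1), the functions $y\mapsto\chi(uy)$ and
$y\mapsto\varepsilon_\chi\chi^*(uy)$ on the $p$-regular elements of $L$ are equal, and
they are non-zero.

Expand this function in the irreducible Brauer characters of $L$, and let $b$ be the
block of one that occurs. Brauer's second main theorem, applied in $G$ and in $H$, gives
$b^G=\bl(\chi)$ and $b^H=\bl(\chi^*)$. By transitivity of block induction,
$\bl(\chi^*)^G=\bl(\chi)$. This completes the proof of Theorem~\ref{thm:main}.

\begin{corollary}
If $X\neq\emptyset$, the bijection of Theorem~\ref{thm:main} restricts to a bijection
$\Irr_{p'}(G)\to\Irr_{p'}(H)$. It respects block induction, the degrees modulo $p$ up to
sign, and the values on $X$ up to the same sign. In particular, $\chi$ and $\chi^*$ have
the same field of values on every subset of $X$.
\end{corollary}

\begin{proof}
The set $X$ contains a $p$-element $u$, and $\chi(u)\equiv\chi(1)$ modulo the maximal
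ideal of $\cO_E$. So no character of $p'$-degree vanishes at $u$, and the claim follows
from Theorem~\ref{thm:main}.
\end{proof}

\begin{example}
Let $G=M_{11}$, $p=3$ and $H=\Nor_G(P)\simeq3^2{:}SD_{16}$. The characters of $G$ that do
not vanish at an element of order $3$ have degrees $1,10,10,10,11,16,16,44,55$. Their
values there are $1,1,1,1,2,-2,-2,-1,1$. The irreducible characters of $H$ have degrees
$1,1,1,1,2,2,2,8,8$, and values $1,1,1,1,2,2,2,-1,-1$. The two lists of values agree up
to order and signs.
\end{example}

\begin{remark}
The geometric part of the proof depends on the balance in Proposition~\ref{prop:local}.
The operator $q\delta$ has bounded powers because the inertia groups are abelian of
exponent dividing $q$. It has a unit eigenvalue at each branch point because the
monodromy there has order divisible by $q$. Some restriction on $P$ is necessary, as the
Suzuki groups show. We do not know whether the method extends to elements of smaller
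order in an abelian Sylow subgroup.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alp} J.~L. Alperin, The main problem of block theory, in \emph{Proceedings of
the Conference on Finite Groups (Park City, 1975)}, Academic Press, 1976, 341--356.

\bibitem{AB} J.~L. Alperin and M.~Brou\'e, Local methods in block theory, \emph{Ann. of
Math.} 110 (1979), 143--157.

\bibitem{BN} O.~Brunat and R.~Nath, The Navarro conjecture for the alternating groups,
\emph{Algebra Number Theory} 15 (2021), 821--862.

\bibitem{CS} M.~Cabanes and B.~Sp\"ath, The McKay conjecture on character degrees,
\emph{Ann. of Math.} 203 (2026), 933--1032.

\bibitem{ChS} L.~Chen and N.~Salter, Section problems for configurations of points on the
Riemann sphere, \emph{Algebr. Geom. Topol.} 20 (2020).

\bibitem{Ch} W.~Y. Chen, Nonabelian level structures, Nielsen equivalence, and Markoff
triples, \emph{Ann. of Math.} 199 (2024), 301--443.

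\bibitem{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental
(SGA~1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{IN} I.~M. Isaacs and G.~Navarro, New refinements of the McKay conjecture for
arbitrary finite groups, \emph{Ann. of Math.} 156 (2002), 333--344.

\bibitem{Ked} K.~S. Kedlaya, \emph{$p$-adic differential equations}, Cambridge University
Press, 2010.

\bibitem{LZ} S.~K. Lando and A.~K. Zvonkin, \emph{Graphs on surfaces and their
applications}, with an appendix by D.~Zagier, Springer, 2004.

\bibitem{Mor} A.~Moret\'o, Alperin's main problem of block theory, arXiv:2605.11988.

\bibitem{Mum} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem{N98} G.~Navarro, \emph{Characters and blocks of finite groups}, Cambridge
University Press, 1998.

\bibitem{N04} G.~Navarro, The McKay conjecture and Galois automorphisms, \emph{Ann. of
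Math.} 160 (2004), 1129--1140.

\bibitem{OAI} OpenAI, The blockwise Alperin weight conjecture, preprint, September 2026,
\texttt{github.com/openai/math}.

\bibitem{Ray} M.~Raynaud, Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999), 87--126.

\bibitem{RS1} L.~Ruhstorfer and A.~A. Schaeffer Fry, The McKay--Navarro conjecture for
the prime 2, arXiv:2211.14237.

\bibitem{RS2} L.~Ruhstorfer and A.~A. Schaeffer Fry, The Isaacs--Navarro Galois
conjecture, arXiv:2509.02300.

\bibitem{Sou} G.~A.~L. Souza, Subnormalizers and character correspondences in
$p$-solvable groups, arXiv:2605.22669.

\bibitem{Wew} S.~Wewers, Three point covers with bad reduction, \emph{J. Amer. Math.
Soc.} 16 (2003), 991--1032.

\end{thebibliography}
\end{document}
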